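\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tu}{\widetilde u}
\newcommand{\tn}{\widetilde n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Collapse for the Zakharov system]{Supersonic collapse and creation of point masses for the three-dimensional Zakharov system}
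\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Zakharov system in three space dimensions has Schwartz solutions which blow up in finite time. They follow the supersonic self-similar law predicted for Langmuir collapse: the field concentrates at the scale $|t|^{2/3}$, and its whole mass is absorbed at finitely many points. The points and the masses can be prescribed arbitrarily. A lens transform turns the approach to a focal point into a semiclassical limit, which we expand to all orders. The expansion is then justified by a modulated energy estimate that loses only a power of $|t|$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
We study the formation of singularities for the Zakharov system
\begin{equation}\label{eq:Z}
 i\pa_tu+\Delta u=nu,\qquad \pa_t^2n-\Delta n=\Delta|u|^2,\qquad x\in\R^3,
\end{equation}
where $u$ is complex valued and $n$ is real valued. It conserves the mass $\|u\|_{L^2}^2$ and the Hamiltonian
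\[
 \int_{\R^3}\Big(|\nabla u|^2+n|u|^2+\frac12n^2+\frac12\big||\nabla|^{-1}\pa_tn\big|^2\Big)dx .
\]
Zakharov \cite{Za} introduced such equations for Langmuir waves in a plasma, and predicted that these waves collapse in three dimensions. The field $u$ digs a cavity in the ion density $n$, it is trapped there, and the cavity shrinks to a point in finite time. The self-similar description of this process was developed in \cite{BZS,ZS} and tested numerically in \cite{LPSSW} (see also \cite{SS}).

Finite time blow-up was proved in dimension two by Glangetas and Merle \cite{GM}, and in dimension four by Krieger and Schmid \cite{KS}. In dimension three, Merle \cite{Me96} showed that a radial solution with negative Hamiltonian either blows up in finite time or is unbounded as $t\to\infty$. A similar alternative holds below the ground state \cite{GNW}. Lower bounds on the rate, assuming that blow-up occurs, are given in \cite{Ma1,CCS}. The closest result to ours is due to Masselin \cite{Ma2}, who constructed the expected self-similar profiles. They solve a limit system, in which two terms of \eqref{eq:Z} are dropped. As far as we know, it has remained open whether any solution of \eqref{eq:Z} itself blows up in finite time. We show here that such solutions exist and that they collapse as predicted.

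Our formal expansion resembles Masaki's analysis \cite{Mas} of the Hartree equation near a focal point. There, a conformal transform taken from \cite{Ca} converts the focusing into a semiclassical limit with a new parameter $h$. The solution is written as $ae^{i\phi/h}$ with a complex amplitude, following Grenier \cite{Gr}. The limit $h=0$ is then improved by a hierarchy of correction terms, each of which solves the linearized limit system with a source produced by the previous ones. We use a transform of the same kind for \eqref{eq:Z}, and the other two steps have loose analogues here.

Place the focal point at $(t,x)=(0,0)$, and set for $t<0$
\[
 \tau=-t,\qquad s=-\log\tau,\qquad y=\frac{x}{\tau^{2/3}},\qquad h=\tau^{1/3}=e^{-s/3}.
\]
We apply the lens transform
\begin{equation}\label{eq:lens}
 u(t,x)=\frac1\tau\,\psi(s,y)\exp\Big(-i\frac{|x|^2}{6\tau}\Big),\qquad n(t,x)=\frac{m(s,y)}{\tau^{4/3}},
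\end{equation}
and write $\psi=ae^{i\phi/h}$, where $a(s,y)$ is complex and $\phi(s)$ is real. With $\omega=h\pa_s(\phi/h)$, the system \eqref{eq:Z} becomes
\begin{equation}\label{eq:sys}
 \left\{\begin{aligned}
 &ih\pa_sa=\Big(-\Delta+m+\omega-\frac{h^2}{18}|y|^2\Big)a,\\
 &A(\pa_s)m=\Delta|a|^2+h^2\Delta m,
 \end{aligned}\right.
\end{equation}
where
\[
 A(\zeta)=\Big(\zeta+\frac23\Lambda+\frac43\Big)\Big(\zeta+\frac23\Lambda+\frac73\Big),\qquad \Lambda=y\cdot\nabla .
\]
In contrast with \cite{Mas}, the parameter $h$ is tied to the time, and the Laplacian of the amplitude survives in the limit. The stationary solutions $(a,m,\omega)=(P,N,\lambda)$ for $h=0$ satisfy
\begin{equation}\label{eq:lsys}
 \Delta P=(\lambda+N)P,\qquad A(0)N=\Delta(P^2).
\end{equation}
There are two obstacles to passing from \eqref{eq:lsys} to \eqref{eq:Z}.
\begin{enumerate}
\item The linearization of \eqref{eq:lsys} degenerates at $y=0$, and the correction terms may resonate with its modes. We nevertheless need smooth corrections of every order.
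\item The potential $n$ has size $\tau^{-4/3}$. A direct use of Gronwall's lemma therefore loses $\exp(C\tau^{-1/3})$, which no expansion in powers of $\tau$ can compensate.
\end{enumerate}
The first is overcome by a Fredholm argument (Proposition \ref{prop:lin}), and the second by a modulated energy (Lemma \ref{lem:low}).

Some further ingredients are borrowed. Solving backward from an approximate solution is Merle's method \cite{Me90}, used with expansions of high order in \cite{KMR}. The expansion of $a$ is of the kind familiar from adiabatic theory \cite{Ka}. The observation that an outgoing transport term gives Fredholm properties at high regularity is used in \cite{MRRS}. Corrections that are polynomial in $\log\tau$ appear in the recent blow-up constructions \cite{CL,SWZ}.

\subsection{Main result I}
We denote by $\cS$ the Schwartz class on $\R^3$, by $\|\cdot\|$ the $L^2$ norm, and by $\|\cdot\|_{-1}$ the $\dot H^{-1}$ norm. We put $\la f,g\ra=\int f\overline g$ and $\la y\ra=(1+|y|^2)^{1/2}$. The symbol $O(\tau^\infty)$ means $O(\tau^Q)$ for every $Q$.

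\begin{definition}
A \emph{profile} is a solution $(P,N,\lambda)$ of \eqref{eq:lsys} such that $\lambda>0$, $P\in\cS$ is radial and positive, and $N$ is real, radial and smooth.
\end{definition}

\begin{theorem}\label{thm:main}
Let $x_1,\dots,x_J\in\R^3$ be distinct, let $(P_j,N_j,\lambda_j)$, $1\le j\le J$, be profiles, and put $y_j=(x-x_j)/\tau^{2/3}$. Then there exist $T>0$ and a solution $(u,n)\in C^\infty([-T,0);\cS\times\cS)$ of \eqref{eq:Z} with the following behavior as $t\uparrow0$.
\begin{enumerate}
\item For every integer $k\ge0$,
\begin{align*}
 \Big\|\nabla^k\Big(u-\sum_j\tau^{-1}e^{3i\lambda_j\tau^{-1/3}}P_j(y_j)\Big)\Big\|&=o(\tau^{-2k/3}),\\
 \Big\|\nabla^k\Big(n-\sum_j\tau^{-4/3}N_j(y_j)\Big)\Big\|&=o(\tau^{-(2k+1)/3}).
\end{align*}
\item Both $\tau^{2/3}\|\nabla u\|$ and $\tau^{1/3}\|n\|$ have finite positive limits, and $|u|^2dx$ converges weakly to $\sum_j\|P_j\|^2\delta_{x_j}$.
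\item In $C^\infty(\R^3\setminus\{x_1,\dots,x_J\})$ we have $u\to0$ and $n\to n^*$, where $|x-x_j|^2n^*(x)\to-\frac32P_j(0)^2$ as $x\to x_j$.
\end{enumerate}
If $J=1$ and $x_1=0$, the solution is radial.
\end{theorem}

\subsection{Main result II}
Profiles exist with any mass, which gives the following statement.

\begin{theorem}\label{thm:main2}
For every $M>0$ there is a profile with $\|P\|^2=M$. Consequently, for any distinct points $x_1,\dots,x_J$ and any positive numbers $M_1,\dots,M_J$, there is a solution of \eqref{eq:Z} with Schwartz data which blows up in finite time, and for which $|u|^2dx$ converges to $\sum_jM_j\delta_{x_j}$ at the blow-up time.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The existence of solutions to \eqref{eq:lsys} is due to Masselin \cite{Ma2}. We give a short proof in order to have exactly the properties used here, namely positivity and smoothness at the origin.
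\item There is no minimal mass for blow-up. This differs from dimension two, where the mass of the ground state is a threshold \cite{GM}.
\item We do not claim that these solutions are stable, nor that every radial solution with negative Hamiltonian blows up in finite time.
\end{enumerate}
\end{remark}

Section \ref{sec:summary} describes the collapse informally, and Section \ref{sec:pre} collects the linear tools. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and Theorem \ref{thm:main2} in Section \ref{sec:profile}.

\section{Summary}\label{sec:summary}
This section is heuristic and is not used in the proofs.
\smallbreak

$\bullet$ {\bf The scale of the cavity}.
Consider a cavity of width $\ell$ in $\R^d$. Conservation of mass gives $|u|^2\sim\ell^{-d}$, and trapping requires $n\sim\ell^{-2}$. Balancing $\pa_t^2n$ with $\Delta|u|^2$ then yields $\ell=\tau^{2/d}$. The period of the trapped field, divided by the remaining time, is $\ell^2/\tau$. The ratio of $\Delta n$ to $\pa_t^2n$ is $\tau^2/\ell^2$. Both are small exactly when $2<d<4$, and for $d=3$ they equal $h$ and $h^2$.
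\smallbreak

$\bullet$ {\bf Inside the cavity}.
The field adjusts almost instantly to the lowest eigenfunction of $-\Delta+n$. The eigenvalue $-\lambda\tau^{-4/3}$ produces the phase $3\lambda\tau^{-1/3}$. The backward sound cone $|x|\le\tau$ occupies only the small region $|y|\le h$, so the collapse is supersonic.
\smallbreak

$\bullet$ {\bf Outside the cavity}.
The field is negligible and $n$ is a free wave. The correction of order $h^k$ may grow as $|y|\to\infty$. In the original variables, however, it has size $|x|^{k/2-2}$ up to logarithms, and so the expansion remains ordered near the focal point.
\smallbreak

$\bullet$ {\bf The growth of perturbations}.
A perturbation of the density shifts the eigenvalue, and hence changes the phase of $u$ by a large amount. This change does not act back on $n$. Once it is removed, the spectral gap controls the rest of the field, and perturbations grow at most like a power of $\tau$.

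\section{Preliminary results}\label{sec:pre}
\subsection{Local existence}
We use the following standard fact \cite{OT} (see also \cite{BC,GTV}).

\begin{proposition}\label{prop:lwp}
For data $(u,n,\pa_tn)$ in $H^\infty(\R^3)^3$, the system \eqref{eq:Z} has a unique maximal solution which is smooth in time with values in $H^\infty$. Near a finite endpoint of its interval of existence, the norm $\|u\|_{H^4}+\|n\|_{H^3}+\|\pa_tn\|_{H^2}$ is unbounded.
\end{proposition}

\subsection{Properties of profiles}
In the rest of this section, $(P,N,\lambda)$ is a profile and $M=\|P\|^2$. We set
\[
 H_0=-\Delta+N+\lambda,\qquad \cT g(y)=g(y)-\frac12\int_0^1\sigma^{5/2}g(\sigma y)\,d\sigma .
\]
For $f\in L^2$, let $\cR f$ denote the solution orthogonal to $P$ of the equation $H_0\cR f=f-M^{-1}\la f,P\ra P$.

\begin{lemma}\label{lem:prof}
\begin{enumerate}
\item We have
\begin{equation}\label{eq:N}
 N=\frac94\cT g,\qquad g=\frac{P^2-P(0)^2}{|y|^2}.
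\end{equation}
Moreover, $|\pa^\alpha N|\lesssim\la y\ra^{-2-|\alpha|}$, and $|y|^2N\to-\frac32P(0)^2$ as $|y|\to\infty$.
\item There is $c>0$ such that $\la H_0\xi,\xi\ra\ge c\|\xi\|_{H^1}^2-c^{-1}|\la\xi,P\ra|^2$.
\item $\cR$ is well defined. It maps $H^k$ boundedly to $H^{k+2}$, and $\cS$ to $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
On radial functions,
\begin{equation}\label{eq:id}
 \begin{gathered}
 \Delta(|y|^2g)=(\Lambda+2)(\Lambda+3)g,\qquad (\Lambda+\tfrac72)\cT=\Lambda+3,\\
 A(0)=\tfrac49(\Lambda+2)(\Lambda+\tfrac72).
 \end{gathered}
\end{equation}
Thus $\frac94\cT g$ solves the second equation of \eqref{eq:lsys}. It is the only smooth radial solution, since the homogeneous solutions are $|y|^{-2}$ and $|y|^{-7/2}$. The function $g$ is smooth and $|\pa^\alpha g|\lesssim\la y\ra^{-2-|\alpha|}$. The rest of (1) follows from $\sigma/\la\sigma y\ra\le1/\la y\ra$ and dominated convergence.

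The essential spectrum of $H_0$ is $[\lambda,\infty)$, and $H_0P=0$ with $P>0$. Hence $0$ is the lowest eigenvalue, and it is simple and isolated. This gives (2), and elliptic regularity gives the $H^k$ bounds. Finally, if $\varphi\in H^\infty$ and $H_0\varphi\in\cS$, then $\varphi=(-\Delta+\lambda)^{-1}(H_0\varphi-N\varphi)$. Each use of this identity gains two powers of decay, so $\varphi\in\cS$.
\end{proof}

\subsection{The linearized limit system}
After elimination of the amplitude, the linearization involves the operator
\[
 \cK m=2\Delta\big(P\,\cR(Pm)\big).
\]
A \emph{polynomial} will mean a function of $(s,y)$ that is polynomial in $s$, with smooth radial coefficients. It is a \emph{Schwartz polynomial} if the coefficients lie in $\cS$.

\begin{proposition}\label{prop:lin}
Let $\zeta_0\in\R$. Let $G=\sum_is^iG_i$ be a real polynomial such that $\Delta^lG_i\in L^2$ for all large $l$. Then there is a real polynomial $m$ with
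\[
 A(\pa_s+\zeta_0)m+\cK m=G,
\]
and each derivative of each coefficient of $m$ grows at most polynomially.
\end{proposition}

\begin{proof}
{\bf Step 1}. For $l\ge1$, let $\cX_l$ be the space of radial $m\in H^{2l}_{\rm loc}$ with $\Delta^lm\in L^2$, normed by
\[
 \|m\|_{\cX_l}^2=\|\Delta^lm\|^2+\sum_{i<l}|\Delta^im(0)|^2 .
\]
Then $\cX_l=\Pi\oplus Y$, where $\Pi$ is spanned by the $|y|^{2i}$ with $i<l$, and $Y$ is defined by $\Delta^im(0)=0$ for $i<l$. The radial solution of $\Delta f=g$, $f(0)=0$, is $f(r)=\int_0^r(1-\rho/r)\rho\,g(\rho)\,d\rho$. Iterating this formula shows that $\Delta^l$ is an isometry of $Y$ onto $L^2_{\rm rad}$. Together with interior regularity, it also gives
\begin{equation}\label{eq:growth}
 \|m\|_{H^{2l}(B(y,1))}\lesssim\la y\ra^{2l}\|m\|_{\cX_l}.
\end{equation}

Put $\varphi=\cR(Pm)$, which is bounded in $H^{2l+2}$ by $\|m\|_{\cX_l}$. The equation for $\varphi$ gives
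\[
 \cK m=-2P^2m+2M^{-1}\la Pm,P\ra P^2+2\big((N+\lambda)P+\Delta P\big)\varphi+4\nabla P\cdot\nabla\varphi .
\]
By Rellich's theorem and the decay of $P$, all terms but the first are compact from $\cX_l$ to $H^{2l}$. Likewise $[\Delta^l,P^2]$ is compact from $\cX_l$ to $L^2$. Define $\cK_0:\cX_l\to Y$ by $\Delta^l\cK_0m=-2P^2\Delta^lm$. Then $\cK-\cK_0$ is compact on $\cX_l$, $\cK_0$ vanishes on $\Pi$, and $\|\cK_0\|\le2\|P\|_{L^\infty}^2$. The last bound does not depend on $l$.
\smallbreak

{\bf Step 2}. The dilation $D_\sigma m(y)=m(\sigma^{2/3}y)$, $0<\sigma\le1$, preserves $\Pi$ and $Y$. Its norm is at most $1$ on $\cX_l$, and equals $\sigma^{4l/3-1}$ on $Y$. Since $\frac23\Lambda D_\sigma=\sigma\pa_\sigma D_\sigma$, the operator
\[
 B_0(\zeta)=\int_0^1\sigma^{\zeta+1/3}(1-\sigma)D_\sigma\,d\sigma
\]
is a right inverse of $A(\zeta)$. This holds on $\cX_l$ if $\Re\zeta>-4/3$. It holds on $Y$ if $c:=\Re\zeta+(4l+1)/3>0$, and there $\|B_0(\zeta)\|\le c^{-2}$.

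Let $B(\zeta)$ be equal to $B_0(\zeta)$ on $Y$ and to the identity on $\Pi$. On the half-plane $c>2\|P\|_{L^\infty}$ we obtain
\[
 (A(\zeta)+\cK)B(\zeta)=I+\cK_0B(\zeta)+C(\zeta),\qquad \|\cK_0B(\zeta)\|\le\tfrac12,
\]
where $C(\zeta)$ is compact and holomorphic. For large real $\zeta$, the left side equals $(I+\cK B_0(\zeta))(A(\zeta)|_\Pi\oplus I_Y)$. This is invertible, because $B_0(\zeta)\to0$ in norm. By the analytic Fredholm theorem, $A(\zeta)+\cK$ has a right inverse $S_l(\zeta)$ which is meromorphic on the half-plane, and
\[
 S_l(\zeta)=B_0(\zeta)\sum_{j\ge0}(-\cK B_0(\zeta))^j\qquad\text{for large real }\zeta .
\]
The terms of this series do not depend on $l$. By analytic continuation, the functions $S_l(\zeta)G_i$ agree for all large $l$ wherever they are defined. The half-planes exhaust $\mathbb C$ as $l\to\infty$.
\smallbreak

{\bf Step 3}. Take $l$ large and set
\[
 m=\Re\sum_i\operatorname*{Res}_{\zeta=\zeta_0}\frac{i!\,e^{(\zeta-\zeta_0)s}}{(\zeta-\zeta_0)^{i+1}}S_l(\zeta)G_i .
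\]
This is polynomial in $s$. Applying $A(\pa_s+\zeta_0)+\cK$ under the residue gives $\sum_is^iG_i$. The coefficients lie in $\cX_l$ for all large $l$, so \eqref{eq:growth} completes the proof.
\end{proof}

\subsection{A class of symbols}
Let $\varrho=(|x|^6+\tau^4)^{1/6}$, which is comparable to $\tau^{2/3}\la y\ra$. We denote by $\Sigma^\gamma$ the set of smooth functions on $\{t<0\}$ such that, for all $i$ and $\alpha$ and some $C=C(i,\alpha)$,
\begin{equation}\label{eq:symb}
 |\pa_t^i\pa_x^\alpha f|\le C\varrho^{\gamma-3i/2-|\alpha|}(1+|\log\varrho|)^C .
\end{equation}

\begin{lemma}\label{lem:symb}
Let $m$ be a polynomial and $f=\tau^{2\gamma/3}m(s,y)$. Then $f\in\Sigma^\gamma$ if $m$ is a Schwartz polynomial, or if $\pa_t^2f\in\Sigma^{\gamma-3}$. In both cases the coefficients of $\pa^\alpha m$ are $O(\la y\ra^{\gamma+1-|\alpha|})$.
\end{lemma}

\begin{proof}
The Schwartz case follows from the chain rule, as does \eqref{eq:symb} in $|y|\le2$ for any polynomial. In $|y|\ge1$ we have $\varrho\sim|x|$. With $\tau_x=|x|^{3/2}$ and $f$ regarded as a function of $(\tau,x)$, we write
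\[
 f(\tau,x)=f(\tau_x,x)+(\tau-\tau_x)\pa_\tau f(\tau_x,x)+\int_{\tau_x}^\tau(\tau-\tau')\pa_\tau^2f(\tau',x)\,d\tau' .
\]
Each term satisfies \eqref{eq:symb}. For the last assertion, use \eqref{eq:symb} at finitely many values of $s$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\subsection{Strategy}
We first solve \eqref{eq:sys} as a formal series in $h$. Summing the series gives a compactly supported approximate solution with an error $O(\tau^\infty)$. We then solve \eqref{eq:Z} backward from a time $t_0<0$ with the approximate solution as data. Two energy estimates bound the difference uniformly in $t_0$, and we let $t_0\to0$.

\subsection{Construction of the correction terms}
Fix a profile. In the formal series below, $\pa_s$ also acts on $h$, by $\pa_sh=-h/3$.

\begin{proposition}\label{prop:formal}
There are complex Schwartz polynomials $a_k$, real polynomials $m_k$, and real polynomials $\omega_k$ in $s$ alone, such that
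\[
 (a,m,\omega)=\sum_{k\ge0}h^k(a_k,m_k,\omega_k)
\]
is a formal solution of \eqref{eq:sys} with $\|a\|^2=M$. Moreover, $(a_0,m_0,\omega_0)=(P,N,\lambda)$, $(a_1,m_1,\omega_1)=0$, and
\[
 n_k:=\tau^{(k-4)/3}m_k(s,y)\in\Sigma^{k/2-2}.
\]
\end{proposition}

\begin{proof}
The equations of order $0$ and $1$ hold with the stated choices. Since $\pa_t^2n_0=\tau^{-10/3}\Delta(P^2)$, Lemma \ref{lem:symb} gives $n_0\in\Sigma^{-2}$.

Let $k\ge2$, and suppose that the terms of order less than $k$ have been found. The first equation at order $k$ reads
\begin{equation}\label{eq:ak}
 H_0a_k+(m_k+\omega_k)P=F_k,
\end{equation}
with the Schwartz polynomial
\[
 F_k=i\Big(\pa_s-\frac{k-1}3\Big)a_{k-1}+\frac{|y|^2}{18}a_{k-2}-\sum_{0<j<k}(m_j+\omega_j)a_{k-j}.
\]
We claim that $\la F_k,P\ra$ is real. Let $(a',m',\omega')$ be the sum of the terms of order less than $k$. Then
\[
 ih\pa_sa'-\Big(-\Delta+m'+\omega'-\frac{h^2}{18}|y|^2\Big)a'=h^kF_k\mod h^{k+1}.
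\]
Pairing with $a'$ and taking imaginary parts, we find that $\frac h2\pa_s\|a'\|^2=h^k\Im\la F_k,P\ra$ modulo $h^{k+1}$. The left side vanishes to this order, because $\|a'\|^2=M$ modulo $h^k$. The claim follows.

Hence, for any real $m_k$, we solve \eqref{eq:ak} and normalize the mass by setting
\begin{gather*}
 \omega_k=M^{-1}\la F_k-m_kP,P\ra,\qquad a_k=\cR(F_k-m_kP)+\beta_kP,\\
 \beta_k=-\frac1{2M}\sum_{0<j<k}\la a_j,a_{k-j}\ra .
\end{gather*}
Both $\omega_k$ and $\beta_k$ are real. The coefficient of $h^k$ in $|a|^2$ is then $-2P\cR(Pm_k)+\Phi_k$, where $\Phi_k$ is a real Schwartz polynomial that does not involve $m_k$. The second equation at order $k$ becomes
\begin{equation}\label{eq:mk}
 A(\pa_s-k/3)m_k+\cK m_k=\Delta m_{k-2}+\Delta\Phi_k .
\end{equation}
By Lemma \ref{lem:symb}, the right side satisfies the hypothesis of Proposition \ref{prop:lin}, which provides $m_k$. Then $Pm_k$, $a_k$ and $\cK m_k$ are Schwartz polynomials. In the variables $(t,x)$, equation \eqref{eq:mk} says that
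\[
 \pa_t^2n_k=\Delta_xn_{k-2}+\tau^{(k-10)/3}(\Delta\Phi_k-\cK m_k)\in\Sigma^{k/2-5}.
\]
Lemma \ref{lem:symb} gives $n_k\in\Sigma^{k/2-2}$.
\end{proof}

\subsection{The approximate solution}
\begin{proposition}\label{prop:app}
Let $0<\delta\le1/2$. There are $T_0>0$ and smooth radial functions $\tu$, $\tn$ on $[-T_0,0)\times\R^3$, supported in $|x|<\delta$ and with $\tn$ real, which have the following properties.
\begin{enumerate}
\item $(\pa_t^2-\Delta)\tn=\Delta|\tu|^2$, and $e:=i\pa_t\tu+\Delta\tu-\tn\tu$ is $O(\tau^\infty)$ in every $H^k$.
\item $\tu=\tau^{-1}e^{i\theta(t)}W(s,y)$, where $W\to P$ in $\cS$ as $s\to\infty$ and $\pa_sW$ is bounded in $\cS$. The phase $\theta$ is real, and
\[
 \theta-3\lambda\tau^{-1/3}\to0,\qquad \tau^{4/3}\theta'\to\lambda,\qquad |\theta''|\lesssim\tau^{-7/3}.
\]
\item $\tn-\tau^{-4/3}N(y)$ satisfies \eqref{eq:symb} with $\gamma=-1$ in $|x|\le\delta$.
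\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a decreasing sequence $\varepsilon_k\le\delta/4$, put
\begin{gather*}
 a^\flat=\chi(4|x|/\delta)\sum_k\chi(h/\varepsilon_k)h^ka_k,\qquad \omega^\flat=\sum_k\chi(h/\varepsilon_k)h^k\omega_k,\\
 n^\flat=\sum_k\chi(\varrho/\varepsilon_k)n_k .
\end{gather*}
Each term is smaller than the bound allowed for the previous order by a positive power of $h$ or $\varrho$. As in Borel's lemma, we may therefore let $\varepsilon_k\to0$ so fast that the following holds for every $K$. The differences $a^\flat-\sum_{k\le K}h^ka_k$ and $\omega^\flat-\sum_{k\le K}h^k\omega_k$ are $O(h^K)$, in $\cS$ and in $\R$ respectively, together with all $s$-derivatives. The difference $n^\flat-\sum_{k\le K}n_k$ satisfies \eqref{eq:symb} with $\gamma=K/2-2$ in $\varrho\le1$. The factor $\chi(4|x|/\delta)$ is harmless, since it differs from $1$ only where $|y|\gtrsim h^{-2}$.

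Since $\omega_1=0$, the function $\tau^{-4/3}(\omega^\flat-\lambda)$ is integrable near $t=0$. Define $\theta$ by $\theta'=\tau^{-4/3}\omega^\flat$ and $\theta-3\lambda\tau^{-1/3}\to0$. Let $W=e^{-ih|y|^2/6}a^\flat$, and define $\tu$ as in (2). This is the function obtained from $(a^\flat,\omega^\flat)$ by \eqref{eq:lens}, and (2) holds.

The function $f=(\pa_t^2-\Delta)n^\flat-\Delta|\tu|^2$ is supported in $|x|\le\delta/2$. By Proposition \ref{prop:formal} and Lemma \ref{lem:symb}, all its derivatives are $O(\varrho^K)$ for every $K$. Thus $f$ extends smoothly to $t=0$ and vanishes to infinite order at the origin. Let $n^\sharp$ solve $(\pa_t^2-\Delta)n^\sharp=-f$ with zero Cauchy data at $t=0$. It is smooth up to $t=0$ and is supported in $|x|\le\delta/2+\tau$. The equation shows that its Taylor series at the origin vanishes, so all its derivatives are $O(\varrho^K)$ as well.

Set $\tn=n^\flat+n^\sharp$ and take $T_0<\delta/2$. The wave equation and (3) follow. Moreover, $\tau^{4/3}\tn-\sum_{k\le K}h^km_k$ and its $y$-derivatives are $O(h^{K-1})$ times a power of $\la y\ra$. As $a^\flat$ is bounded in $\cS$, the first equation of \eqref{eq:sys} holds up to $O(h^{K-1})$ in $\cS$ for every $K$. This gives the bound on $e$.
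\end{proof}

We return to the setting of Theorem \ref{thm:main}. Choose $\delta$ so that the balls $B(x_j,2\delta)$ are disjoint. Let $\tu_j,\tn_j,\theta_j,e_j$ be given by Proposition \ref{prop:app} for the $j$-th profile, translated to $x_j$. From now on $\tu,\tn,e$ denote their sums over $j$. The supports are disjoint, so property (1) holds for the sums. Each spatial derivative of $\tu,\tn,\pa_t\tu,\pa_t\tn$ is bounded by a power of $\tau^{-1}$.

\subsection{The modulated energy estimate}
Let $t_0<0$. Let $(u,n)$ be the solution of \eqref{eq:Z} with the same Cauchy data as $(\tu,\tn)$ at $t_0$, and let $I=[t_*,t_0]\subset[-T_0,0)$ be an interval on which it exists. The differences $\eta=u-\tu$ and $\nu=n-\tn$ solve
\begin{equation}\label{eq:diff}
 \left\{\begin{aligned}
 &i\pa_t\eta=L\eta+\nu\tu+\nu\eta-e,\qquad L:=-\Delta+\tn,\\
 &(\pa_t^2-\Delta)\nu=\Delta\big(2\Re(\overline{\tu}\eta)+|\eta|^2\big),
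 \end{aligned}\right.
\end{equation}
with zero data at $t_0$. By Duhamel's formula, $\nu$ and $\pa_t\nu$ belong to $\dot H^{-1}$. We put
\[
 \cN_k(t)=\|\eta\|_{H^{k+1}}+\|\nu\|_{H^k}+\big\||\nabla|^{-1}\pa_t\nu\big\|_{H^k}.
\]
In the next two lemmas no constant depends on $I$. The exponents $C$ and $\kappa_k$ are also independent of $Q$ and $K$, while $K'$ and the implicit multiplicative constants may depend on them.

\begin{lemma}\label{lem:low}
If $T_0$ is small, there is $\kappa_0>0$ with the following property. If $Q\ge\kappa_0$ and $\cN_3\le K\tau^Q$ on $I$, then $\cN_0\le K'\tau^{2Q-\kappa_0}$ on $I$.
\end{lemma}

\begin{proof}
{\bf Step 1}. We remove the phase directions. Set
\[
 c_j=\frac{\la\eta,\tu_j\ra}{\|\tu_j\|^2},\qquad \nu_j=\frac{\int\nu|\tu_j|^2}{\|\tu_j\|^2},\qquad \xi=\eta-\sum_jc_j\tu_j ,
\]
so that $\la\xi,\tu_j\ra=0$ and $\nu_j(t)$ is real. We have $i\pa_t\tu_j=L\tu_j+e_j$ and $\|\tu_j\|\to\|P_j\|$. Since $L$ is self-adjoint and $\|\nu\eta\|_{H^1}\lesssim\tau^{2Q}$, it follows from \eqref{eq:diff} that
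\begin{equation}\label{eq:c}
 c_j'=-i\nu_j+O(\tau^{2Q-C}),\qquad c_j(t_0)=0 .
\end{equation}
In particular, $\Re c_j=O(\tau^{2Q-C})$. Therefore
\begin{equation}\label{eq:xi}
 \left\{\begin{aligned}
 &i\pa_t\xi=L\xi+\sum_j(\nu-\nu_j)\tu_j+F,\\
 &(\pa_t^2-\Delta)\nu=\Delta\big(2\Re(\overline{\tu}\xi)+G\big),
 \end{aligned}\right.
\end{equation}
where $G=|\eta|^2+2\sum_j(\Re c_j)|\tu_j|^2$ and $\|F\|_{H^1}+\|G\|_{H^1}\lesssim\tau^{2Q-C}$.
\smallbreak

{\bf Step 2}. Take smooth real functions $\chi_0,\dots,\chi_J$ with $\sum\chi_j^2=1$, such that for $j\ge1$ the function $\chi_j$ equals $1$ on $B(x_j,\delta)$ and is supported in $B(x_j,2\delta)$. Put $\Omega_0=\tau^{-4/3}$, $\Omega_j=\theta_j'$ for $j\ge1$, and $\Omega=\sum\chi_j^2\Omega_j$. Proposition \ref{prop:app} gives
\begin{equation}\label{eq:Om}
 \|\pa_t(\tn+\Omega)\|_{L^\infty}\lesssim\tau^{-7/3},\qquad\|\nabla\Omega\|_{L^\infty}\lesssim\tau^{-4/3}.
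\end{equation}
With $\tn_0=0$, we have the localization formula
\[
 \la(L+\Omega)\xi,\xi\ra=\sum_{j=0}^J\Big(\la(-\Delta+\tn_j+\Omega_j)\chi_j\xi,\chi_j\xi\ra-\|\xi\nabla\chi_j\|^2\Big).
\]
For $j\ge1$, the function $\chi_j\xi$ is orthogonal to $\tu_j$. In the variable $y_j$, the potential $\tau^{4/3}(\tn_j+\Omega_j)$ converges uniformly to $N_j+\lambda_j$, and $\tau e^{-i\theta_j}\tu_j$ converges to $P_j$ in $L^2$. By Lemma \ref{lem:prof}(2), for small $T_0$,
\[
 \la(L+\Omega)\xi,\xi\ra\sim\|\xi\|_*^2:=\|\nabla\xi\|^2+\tau^{-4/3}\|\xi\|^2 .
\]

Define
\[
 \cE=\la(L+\Omega)\xi,\xi\ra+2\Re\la\nu\tu,\xi\ra+\tfrac12\|\nu\|^2+\tfrac12\|\pa_t\nu\|_{-1}^2 .
\]
We have $|\la\nu\tu,\xi\ra|\le\|\nu\|_{-1}\|\nabla(\overline{\tu}\xi)\|\lesssim\tau^{-1}\|\nu\|_{-1}\|\xi\|_*$. Hence, for a large fixed $C_0$,
\begin{equation}\label{eq:coer}
 \cH:=\cE+C_0\tau^{-2}\|\nu\|_{-1}^2\sim\|\xi\|_*^2+\|\nu\|^2+\|\pa_t\nu\|_{-1}^2+\tau^{-2}\|\nu\|_{-1}^2 .
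\end{equation}
\smallbreak

{\bf Step 3}. The last two terms of $\cE$ have derivative $-\int\pa_t\nu\,(2\Re(\overline{\tu}\xi)+G)$. Thus
\begin{align*}
 \cE'={}&\la\pa_t(\tn+\Omega)\xi,\xi\ra+2\Re\la L\xi+\nu\tu,\pa_t\xi\ra+2\Re\la\pa_t\xi,\Omega\xi\ra\\
 &+2\Re\la\nu\pa_t\tu,\xi\ra-\int G\pa_t\nu .
\end{align*}
In the second term we substitute $L\xi+\nu\tu=i\pa_t\xi+\sum\nu_j\tu_j-F$ and use $\la\tu_j,\pa_t\xi\ra=-\la\pa_t\tu_j,\xi\ra$. In the third we use \eqref{eq:xi} and the fact that $\Omega=\Omega_j$ on the support of $\tu_j$. With $v_j=(\pa_t-i\Omega_j)\tu_j$, the result is
\begin{equation}\label{eq:dE}
 \begin{aligned}
 \cE'={}&\la\pa_t(\tn+\Omega)\xi,\xi\ra+2\Im\la\nabla\xi,\xi\nabla\Omega\ra+2\sum_j\Re\la(\nu-\nu_j)v_j,\xi\ra\\
 &-2\Re\la F,\pa_t\xi\ra+2\Im\la F,\Omega\xi\ra-\int G\pa_t\nu .
 \end{aligned}
\end{equation}
The fast oscillation has dropped out of $v_j$. Indeed,
\[
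 v_j=\tau^{-2}e^{i\theta_j}\big(\pa_s+\tfrac23\Lambda+1\big)W_j
\]
is $\tau^{-2}$ times a bounded family of Schwartz functions of $y_j$. Also
\begin{equation}\label{eq:nuj}
 |\nu_j|\lesssim\|\nu\|_{-1}\big\|\nabla|\tu_j|^2\big\|\lesssim\tau^{-5/3}\|\nu\|_{-1}.
\end{equation}
Using $\|v_j\|\lesssim\tau^{-1}$ and $\|\xi\|\le\tau^{2/3}\|\xi\|_*$, we get
\[
 |\la(\nu-\nu_j)v_j,\xi\ra|\lesssim\tau^{-2}\|\nu\|_{-1}\|\xi\|_* .
\]
By this bound, \eqref{eq:Om} and \eqref{eq:coer}, the first line of \eqref{eq:dE} is $O(\cH/\tau)$, with a constant that depends only on the approximate solution. The same is true of the derivative of $\tau^{-2}\|\nu\|_{-1}^2$.

For the second line of \eqref{eq:dE}, note that $\|\pa_t\xi\|_{H^{-1}}\lesssim\tau^{-C}\cH^{1/2}+\|F\|$. Young's inequality then yields
\[
 |\cH'|\le C_1\frac{\cH}{\tau}+K'\tau^{4Q-C},\qquad\cH(t_0)=0,
\]
where $C_1$ is independent of $Q$ and $K$. We multiply by $\tau^{-C_1}$ and integrate in the direction of increasing $\tau$. If $4Q\ge C+C_1$, this gives $\cH\lesssim\tau^{4Q-C}$. Finally, \eqref{eq:c} and \eqref{eq:nuj} give $|c_j|\lesssim\tau^{2Q-C}$ after enlarging $C$. The bound on $\cN_0$ follows.
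\end{proof}

\subsection{Estimates of higher derivatives}
\begin{lemma}\label{lem:high}
For each $k\ge1$ there is $\kappa_k>0$ with the following property. If $Q\ge\kappa_k$, and if $\cN_3\le1$ and $\cN_{k-1}\le K\tau^Q$ on $I$, then $\cN_k\le K'\tau^{Q-\kappa_k}$ on $I$.
\end{lemma}

\begin{proof}
Write \eqref{eq:diff} as $i\pa_t\eta+\Delta\eta=Z-e$ and $(\pa_t^2-\Delta)\nu=\Delta V$, where $Z=nu-\tn\tu$ and $V=|u|^2-|\tu|^2$. For $|\alpha|=k$, put $f=\pa^\alpha\eta$, $g=\pa^\alpha\nu$, and
\[
 E_\alpha=\|\nabla f\|^2+\tfrac12\|g\|^2+\tfrac12\|\pa_tg\|_{-1}^2+2\Re\la\pa^\alpha Z,f\ra-\int n|f|^2 .
\]
We have $\pa_tZ=n\pa_t\eta+u\pa_t\nu+\eta\pa_t\tn+\nu\pa_t\tu$. When $E_\alpha$ is differentiated, the terms containing $n\pa_tf$ and $u\pa_tg$ cancel, and there remains
\begin{align*}
 E_\alpha'={}&2\Re\big\la[\pa^\alpha,n]\pa_t\eta+[\pa^\alpha,u]\pa_t\nu+\pa^\alpha(\eta\pa_t\tn+\nu\pa_t\tu),f\big\ra-\int\pa_tn\,|f|^2\\
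 &-\int\pa_tg\,\big(\pa^\alpha V-2\Re(\overline uf)\big)+2\Re\la\pa^\alpha e,\pa_tf\ra .
\end{align*}
The assumption $\cN_3\le1$ bounds $\eta$ and $\nu$ in $W^{1,\infty}$, and it bounds $\pa_t\nu$ and $\pa_t\eta$ in $L^\infty$ by $\tau^{-C}$. We use the Moser product estimate and the commutator estimate
\[
 \|[\pa^\alpha,w]z\|\lesssim\|\nabla w\|_{L^\infty}\|z\|_{H^{k-1}}+\|w\|_{H^k}\|z\|_{L^\infty}.
\]
They show that $\|Z\|_{H^k}$, $\|\pa_t\eta\|_{H^{k-1}}$, and the $L^2$ norm of the expression paired with $f$ above, are all $O(\tau^{-C}(\cN_k+\tau^Q))$. Every factor in $\pa^\alpha V-2\Re(\overline uf)$ has at most $k-1$ derivatives on $\eta$. Hence the gradient of this function is $O(\tau^{-C}\|\eta\|_{H^k})$ in $L^2$. Since $\|f\|\le\|\eta\|_{H^k}\le\cN_{k-1}\lesssim\tau^Q$, we conclude that
\[
 |E_\alpha'|\lesssim\tau^{Q-C}(\cN_k+\tau^Q),\qquad
 \cN_k^2\lesssim\sum_{|\alpha|=k}|E_\alpha|+\tau^{Q-C}(\cN_k+\tau^Q).
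\]
Let $\mu(t)=\sup_{[t,t_0]}\cN_k$. As $E_\alpha(t_0)=0$, for $Q\ge C$ we obtain $\mu^2\lesssim\tau^{Q-C}(\mu+\tau^Q)$. Thus $\mu\lesssim\tau^{Q-C}$.
\end{proof}

\subsection{End of the proof}
Let $\kappa=\kappa_0+\dots+\kappa_3$ and assume $T_0\le1$. For $Q\ge\kappa$, Lemmas \ref{lem:low} and \ref{lem:high} give
\begin{equation}\label{eq:boot}
 \cN_3\le\min(1,K\tau^Q)\ \text{on }I\quad\Longrightarrow\quad\cN_3\le K'\tau^{2Q-\kappa}\ \text{on }I .
\end{equation}
Take $K=1$ and $Q=\kappa+1$, and choose $T\le T_0$ with $K'T\le1/2$. By continuity and Proposition \ref{prop:lwp}, for every $t_0\in(-T,0)$ the solution exists on $[-T,t_0]$ and satisfies $\cN_3\le\tau^{\kappa+1}$ there. Iterating \eqref{eq:boot} gives $\cN_3=O(\tau^\infty)$. Lemma \ref{lem:high} then gives
\begin{equation}\label{eq:flat}
 \cN_k=O(\tau^\infty)\quad\text{for every }k,
\end{equation}
uniformly in $t_0$. The equations bound the time derivatives as well. By Ascoli's theorem, a sequence of these solutions with $t_0\to0$ converges in $C^\infty_{\rm loc}$ to a solution $(u,n)$ on $[-T,0)$ that satisfies \eqref{eq:flat}. For $J=1$ and $x_1=0$, the approximating solutions are radial by uniqueness, and so is the limit.

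We check that the solution lies in $\cS$. The source in $i\pa_t\eta+\Delta\eta-n\eta=\nu\tu-e$ has compact support and is $O(\tau^\infty)$. For the bounded weight $w=\la x\ra^k\la\varepsilon x\ra^{-k}$ we have, uniformly in $\varepsilon\in(0,1)$,
\[
 \Big|\frac d{dt}\|w\pa^\alpha\eta\|\Big|\lesssim\|\la x\ra^{k-1}\nabla\pa^\alpha\eta\|+\tau^{-C}\sum_{|\beta|<|\alpha|}\|w\pa^\beta\eta\|+O(\tau^\infty).
\]
We integrate from $t=0$ and let $\varepsilon\to0$. Induction on $k$, and for fixed $k$ on $|\alpha|$, shows that $\eta=O(\tau^\infty)$ in $\cS$. The same then holds for $\nu$ and $\pa_t\nu$, since $\nu$ solves a wave equation with such a source and with zero data at $t=0$.

By \eqref{eq:flat}, it suffices to verify (1)--(3) of the theorem for $(\tu,\tn)$. The assertions on $u$ follow from Proposition \ref{prop:app}(2). Proposition \ref{prop:app}(3) and Lemma \ref{lem:prof}(1) give
\[
 \big\|\nabla^k\big(\tn_j-\tau^{-4/3}N_j(y_j)\big)\big\|\lesssim1+\tau^{(1-2k)/3}|\log\tau|^C,
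\]
which proves the assertions on $n$ in (1) and (2). Away from the points $x_j$, all derivatives of $\tn$ are bounded up to $t=0$, so the limit $n^*$ exists. Since $\tau^{-4/3}N_j(y_j)\to-\frac32P_j(0)^2|x-x_j|^{-2}$, Proposition \ref{prop:app}(3) gives its behavior near $x_j$. \qed

\section{Proof of Theorem \ref{thm:main2}}\label{sec:profile}
If $(P,N,\lambda)$ is a profile and $\mu>0$, then so is $(P(\mu\,\cdot),\mu^2N(\mu\,\cdot),\mu^2\lambda)$, and its mass is $\mu^{-3}\|P\|^2$. In view of Theorem \ref{thm:main}, it is therefore enough to find one profile. We write $P=\sqrt b\,p$ and $r=|y|$. By \eqref{eq:id}, it suffices to solve
\begin{equation}\label{eq:shoot}
 p''+\frac2rp'=(\lambda+N)p,\qquad N=\frac{9b}4\cT\Big[\frac{p^2-1}{r^2}\Big],\qquad p(0)=1 .
\end{equation}
Put $b_j=2j(4j+3)/9$. We use $b\in[b_1,b_2)=[\frac{14}9,\frac{44}9)$ as a shooting parameter and fix $\lambda=\frac{27}7(b-b_1)$.
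\smallbreak

{\bf Step 1}. We construct a smooth solution near the origin. Let $z=r^2$ and $\varphi=p-1=\sum_{j\ge1}p_jz^j$. Since $\cT z^{j-1}=\frac{4j+2}{4j+3}z^{j-1}$, equation \eqref{eq:shoot} is equivalent to
\[
 \sum_{j\ge1}d_jp_jz^j=\lambda z+\mathcal Q(\varphi),\qquad d_j=\frac{9(2j+1)}{4j+3}(b_j-b),
\]
where $\mathcal Q(\varphi)=\frac{9b}4z\cT[\varphi^2/z]+z\varphi(\lambda+N)$. The coefficient of $z^j$ in $\mathcal Q(\varphi)$ involves only $p_1,\dots,p_{j-1}$. The equations for $j=1,2$ are solved by
\[
 p_1=-1,\qquad p_2=\frac1{d_2}\Big(6+\frac{45b}{22}\Big).
\]
Note that $p_2\to+\infty$ as $b\uparrow b_2$, while $d_j\ge1$ for $j\ge3$.

In the algebra norm $|\varphi|_\rho=\sum|p_j|\rho^j$ we have
\[
 |\mathcal Q(\varphi)|_\rho\le C(\rho|\varphi|_\rho+|\varphi|_\rho^2+|\varphi|_\rho^3),
\]
and the corresponding Lipschitz bound, uniformly in $b$. Suppose that $\rho$ is smaller than an absolute constant and that $p_2\rho\le2$. Then the equations for $j\ge3$ are solved by a contraction, and
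\begin{equation}\label{eq:local}
 p=1-z+p_2z^2+q,\qquad q=\sum_{j\ge3}p_jz^j,\qquad|q|_\rho\le C\rho^2 .
\end{equation}
The solution depends continuously on $b\in[b_1,b_2)$. For $r>0$, equation \eqref{eq:shoot} is a regular differential system for $p$, $p'$ and $\int_0^r\sigma^{1/2}(p(\sigma)^2-1)\,d\sigma$. The solution thus continues as long as $p$ is bounded.
\smallbreak

{\bf Step 2}. Let $r_b\in(0,\infty]$ be maximal such that $0<p<1$ on $(0,r_b)$. For $i=0,1$, let $B_i$ be the set of $b$ for which $r_b<\infty$ and $p(r_b)=i$.

In both cases $p'(r_b)\ne0$. For $B_0$ this is uniqueness for the linear equation satisfied by $p$. For $B_1$, the function $(p^2-1)/r^2$ vanishes at $r_b$ and is negative before, so $N(r_b)>0$. If $p'(r_b)$ were zero, we would have $p''(r_b)>0$, and then $p>1$ just before $r_b$, which is false. By continuous dependence and \eqref{eq:local}, the disjoint sets $B_0$ and $B_1$ are open in $[b_1,b_2)$.

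If $b$ is close to $b_2$, we may take $\rho=2/p_2$ in \eqref{eq:local}. Then $p>0$ for $z\le\rho$, and $p=1+\rho+O(\rho^2)>1$ at $z=\rho$. Hence $b\in B_1$.

We next show that $b_1\in B_0$. Here $\lambda=0$. By \eqref{eq:id},
\begin{equation}\label{eq:Nmon}
 (r^{7/2}N)'=\frac{9b}4\big(2r^{3/2}pp'-r^{1/2}(1-p^2)\big).
\end{equation}
As long as $p>0$ and $p'\le0$, this gives $N<0$, and so $(r^2p')'=r^2Np<0$. Thus $p$ decreases strictly on $(0,r_b)$, and $b_1\notin B_1$. Suppose that $r_b=\infty$. Then $p$ decreases to some $p_\infty\in[0,1)$, and \eqref{eq:Nmon} implies
\[
 \limsup_{r\to\infty}r^2N\le-\frac73(1-p_\infty^2).
\]
If $p_\infty>0$, then $(r^2p')'\le-c<0$ for large $r$, which forces $p\to-\infty$. If $p_\infty=0$, then $(rp)''=N\,rp$ with $N\le-2/r^2$ for large $r$. Since $2>1/4$, Sturm comparison with the Euler equation shows that $p$ has a zero. Both cases are contradictory, so $b_1\in B_0$.
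\smallbreak

{\bf Step 3}. The interval $[b_1,b_2)$ is connected, so some $b\in(b_1,b_2)$ lies in neither $B_0$ nor $B_1$. For this $b$ we have $\lambda>0$ and $0<p<1$ on $(0,\infty)$. It follows that $N=O(\la r\ra^{-2})$. Iterating the identity $p=-(-\Delta+\lambda)^{-1}(Np)$ shows that $p$ and $p'$ decay faster than any power of $r$. Differentiating \eqref{eq:shoot} gives the same for the higher derivatives. Thus $(\sqrt b\,p,N,\lambda)$ is a profile. \qed

\end{document}
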